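\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{hyp*}{Hyp($\Sigma$)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sM}{\mathsf{M}}
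\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\Lie}{Lie}

\title[Mordell--Weil groups over ray class towers]{Mordell--Weil groups over ray class towers at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a simple abelian variety over a number field $F$ in which an odd prime $p$ splits completely. Suppose that $A$ is semistable and non-ordinary above $p$, with large and independent local monodromy groups. We prove that the points of $A$ over the ray class field of conductor $\mathfrak{m}p^{\infty}$ form a finitely generated group. In particular the rank of $A$ is bounded in the compositum of all the $\Zp$-extensions of $F$. Nothing is assumed about modularity, $L$-values or Selmer groups.
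\end{abstract}

\maketitle

\section{Introduction}
Throughout, $p$ is an odd prime and $\Qb$ is regarded as a subfield of $\Qpb$. Let $F$ be a number field, let $\mathfrak{m}$ be a non-zero ideal of $F$, and let $F_{\infty}$ be the union of the ray class fields of conductor $\mathfrak{m}p^{n}$. The group $\Gal(F_{\infty}/F)$ is the product of a finite group and $\Zp^{d}$, where $d$ exceeds the number of complex places of $F$. Let $A$ be an abelian variety over $F$ which is simple over $F$. Mazur \cite{Maz1,Maz2} asked for which $\Zp$-extensions of $F$ the points of $A$ form a finitely generated group, and expected this always to be so for the cyclotomic one. The purpose of this paper is to answer the question, for all $\Zp$-extensions and for $F_{\infty}$ itself, when $A$ has sufficiently general non-ordinary reduction above $p$.

Our assumptions are local. For a prime $w\mid p$, take the formal group of a semistable model of $A$ over an extension of $F_{w}$, divide it by its multiplicative part, and let $W_{w}$ be the rational Tate module of the quotient. This is a symplectic representation of $G_{F_{w}}$, and it is zero exactly when $A$ is potentially ordinary at $w$ (a toric part being allowed). Let $\Sigma$ be the set of $w\mid p$ with $W_{w}\neq 0$. The following is assumed throughout.

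\begin{hyp*}
For each $w\in\Sigma$ we have $F_{w}=\Qp$, and $A$ is semistable at $w$.
\end{hyp*}

Thus all the $W_{w}$ are representations of $G_{\Qp}$. We say that $v\in\Sigma$ is \emph{large} if the Zariski closure of the image of $G_{\Qp}$ in $\GL(W_{v})$ contains $\Sp(W_{v})$. A prime $w\in\Sigma\setminus\{v\}$ is \emph{linked} to a large prime $v$ if the adjoint representation $\fsp(W_{v})$ is a subquotient of $\End(W_{w})$. A large prime to which no prime is linked is called \emph{isolated}.

\begin{theorem}\label{thm1}
Let $F\subset F'\subset F_{\infty}$, and suppose that the inertia groups of the isolated primes generate an open subgroup of $\Gal(F'/F)$. Then $A(F')$ is finitely generated. In particular, if every prime above $p$ is isolated, then $A(F_{\infty})$ is finitely generated.
\end{theorem}

One isolated prime therefore suffices for every $\Zp$-extension in which it ramifies. The conditions can sometimes be read off from the reductions of $A$. If $A$ has good reduction of $p$-rank $\dim A-1$ at a prime $w$ with $F_{w}=\Qp$, then the characteristic polynomial of Frobenius has a unique factor $x^{2}-a_{w}x+p$ with $a_{w}\in p\Zp$.

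\begin{corollary}\label{cor1}
Suppose that $p$ splits completely in $F$ and that $A$ has good reduction of $p$-rank $\dim A-1$ at every $w\mid p$. If the numbers $a_{w}^{2}$ are non-zero and distinct, then $A(F_{\infty})$ is finitely generated.
\end{corollary}

For instance this applies, with $p=3$, to the Jacobian of
$$
y^{2}=x^{5}-(1+\sqrt{-2})x^{3}+x^{2}+2
$$
over $\Q(\sqrt{-2})$, and to that of every genus two curve congruent to it modulo $3$. For smaller $p$-rank, a criterion for largeness is given in Proposition \ref{crit}.

Theorem \ref{thm1} is deduced from a result which allows linked primes. Fix a topological generator $\gamma$ of the wild inertia subgroup of $\Gal(\Qp^{\mathrm{ab}}/\Qp)$, and for $w\in\Sigma$ let $\gamma_{w}$ be its image in $\Gal(F_{\infty}/F)$. By a \emph{$v$-relation} on a finite order character $\theta:\Gal(F_{\infty}/F)\rightarrow\Qpb^{\times}$ we mean an equation
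$$
\theta(\gamma_{v})^{a}=1\qquad\text{or}\qquad\theta(\gamma_{v})^{a}=\theta(\gamma_{w})^{b},
$$
where $a,b\in\Zp$, $a\neq 0$, and $w$ is linked to $v$.

\begin{theorem}\label{thm2}
Let $v$ be a large prime. There are finitely many $v$-relations such that every character occurring in $A(F_{\infty})\otimes\Qpb$ satisfies one of them.
\end{theorem}

\begin{corollary}\label{cor2}
Suppose that $F$ is imaginary quadratic and that one of the primes above $p$ is large. Then the rank of $A$ over the $n$-th layer of the $\Zp^{2}$-extension of $F$ is $O(p^{n})$.
\end{corollary}

Earlier results on Mazur's question rest on global information. For modular abelian varieties over $\Q$, finite generation in cyclotomic towers follows from Kato's Euler system \cite{Kato} and Rohrlich's non-vanishing theorem \cite{Roh}. At ordinary primes, Mazur's control theorem \cite{Maz1} gives it when the Selmer group over the base is finite. Recent work on general $\Zp$-extensions \cite{GHKL,KL,Lim} likewise imposes arithmetic conditions on $A$. At supersingular primes, Lei and Ponsinet \cite{LP} give a criterion for the rank to be bounded in the cyclotomic extension, assuming that signed Selmer groups are cotorsion. The bound of Corollary \ref{cor2} was proved for elliptic curves over $\Q$ by Lei and Sprung \cite{LS}, and was studied for supersingular abelian varieties, under further hypotheses, by Dion and Ray \cite{DR}. Theorem \ref{thm1} replaces such a growth estimate by finite generation, for any $d$ and whatever the rank of $A(F)$.

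The proof runs as follows. As $\theta$ varies, the image of the global cohomology of $V_{p}A\otimes\theta^{-1}$ in the local cohomology is defined over the Iwasawa algebra. The Bloch--Kato subspace at $w\in\Sigma$ is instead the kernel of a value of the logarithm matrix of B\"uy\"ukboduk and Lei \cite{BL}, whose entries are unbounded. This matrix satisfies difference equations for the substitutions $\theta\mapsto\theta^{a}$, and we show that their Galois group contains the derived group of the local monodromy group. This step compares zeros with growth by means of weak admissibility, an idea found in the work of Perrin-Riou \cite{PR2} and Berger \cite{Ber} on universal norms. Specialising to one-parameter families carries the result over to several variables. The Bloch--Kato subspace at $v$ is then in general position with respect to anything defined over the Iwasawa algebra, and global reciprocity forces the Selmer classes for $\theta$ or for $\theta^{-1}$ to have trivial component in $W_{v}$. The corresponding points have $p$-adic logarithms in a fixed proper subspace, and a transcendence theorem of Waldschmidt \cite{Wal1,Wal2} bounds their rank.

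Some comments on the hypotheses are in order. The exception for linked primes is necessary. An elliptic curve over $\Q$ with $a_{3}=\pm3$ has two large, linked primes over an imaginary quadratic field in which $3$ splits, and under the Heegner hypothesis its rank is unbounded in the anticyclotomic $\Z_{3}$-extension \cite{Cor}. The need for a large prime, on the other hand, is a limitation of the method. We obtain nothing when $A$ is ordinary above $p$, or for elliptic curves with all $a_{w}=0$, so Mazur's question is not settled here in general. Nor do we bound Tate--Shafarevich groups.

\section{Notation and Preliminaries}

\subsection{Iwasawa algebras and twisting}\label{iw}
Let $L$ be a finite extension of $\Qp$ in $\Qpb$, with ring of integers $\cO$. For $\Gamma\cong\Zp^{d}$ we put $\Lambda=\cO[[\Gamma]][1/p]$, and let $\cH\supset\Lambda$ be the ring of rigid analytic functions over $L$ on the open polydisc of characters of $\Gamma$. Their fields of fractions are $\cF\subset\cK$. For $a\in\Zp^{\times}$, the map $g\mapsto g^{a}$ induces an $L$-linear automorphism $\sigma_{a}$ of each of these rings. When $\Gamma=\Zp$, with generator $1+X$, we write $\Lambda_{1},\cH_{1},\cF_{1},\cK_{1}$.

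For $n\geq1$ let $\|\cdot\|_{n}$ be the supremum norm on the disc $|X|\leq|\zeta-1|$, where $\zeta$ has order $p^{n}$. These norms are multiplicative and increase with $n$, and $\Lambda_{1}$ is the set of $f\in\cH_{1}$ for which $\|f\|_{n}$ is bounded. Let $\Phi_{m}$ be the $p^{m}$-th cyclotomic polynomial in $1+X$, and put $\ell=\log(1+X)/X=\prod_{m\geq1}\Phi_{m}/p$. We have
\begin{equation}\label{norms}
\|\ell\|_{n}\asymp p^{n},\qquad \|\Phi_{m}/p-1\|_{n}\ll p^{n-m}\quad(m>n).
\end{equation}

Let $\widehat{\Gamma}$ be the group of finite order characters $\Gamma\rightarrow\Qpb^{\times}$. Given an ultrafilter $\fU$ on $\widehat{\Gamma}$, we say that a property holds for \emph{almost all} $\chi$ if it holds on a member of $\fU$, and we write $\Omega$ for the corresponding ultrapower of $\Qpb$. We call $\fU$ \emph{generic} if the evaluation map $\Lambda\rightarrow\Omega$ is injective, so that $\cF\subset\Omega$.

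\begin{lemma}\label{generic}
Let $\fU$ be an ultrafilter on the set of finite order characters of $\Gal(F_{\infty}/F)$. There are a quotient $\Gamma\cong\Zp^{d}$ of $\Gal(F_{\infty}/F)$, for some $d\geq0$, and a finite order character $\psi$, such that $\psi\widehat{\Gamma}\in\fU$ and the induced ultrafilter on $\widehat{\Gamma}$ is generic.
\end{lemma}
\begin{proof}
Finitely many cosets $\psi\widehat{\Gamma}$ cover all the characters, so we may choose one in $\fU$ with $d$ minimal. By a theorem of Monsky \cite{Mon}, the zeros in $\widehat{\Gamma}$ of a non-zero element of $\Lambda$ lie in finitely many sets $\{\chi:\chi(g)=\varepsilon\}$ with $g\in\Gamma\setminus\Gamma^{p}$. Each of these is a coset of the character group of $\Gamma/g^{\Zp}\cong\Zp^{d-1}$, so none of them is in the ultrafilter.
\end{proof}

For a $p$-adic Galois representation $Y$ and a finite order character $\theta$, we put $Y_{\theta}=Y\otimes_{\Qp}\Qpb(\theta^{-1})$. In the situation of the lemma, take $L$ to contain the values of $\psi$, and let $Y_{\Lambda}$ be $Y\otimes_{\Qp}\Lambda$ twisted by the inverse of the product of $\psi$ and the tautological character. The local cohomology of $Y_{\Lambda}$, and its global cohomology with restricted ramification, are computed by bounded complexes of finite free $\Lambda$-modules whose specialisations at $\chi$ compute the cohomology of $Y_{\psi\chi}$ (see \cite{Nek}). Ultraproducts are exact and $\Omega$ is flat over $\Lambda$. Hence, functorially,
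\begin{equation}\label{ultra}
\prod\nolimits_{\fU}H^{1}(Y_{\psi\chi})=H^{1}(Y_{\Lambda})\otimes_{\Lambda}\Omega,
\end{equation}
where $\prod_{\fU}$ denotes the ultraproduct.

\subsection{Local monodromy groups}\label{mon}
Put $V=V_{p}A$, and fix a polarisation of $A$ over $F$. For $w\mid p$, let $V^{c}_{w}\subset V$ be the rational Tate module of the formal group of a semistable model, and let $V^{m}_{w}\subset V^{c}_{w}$ be that of its multiplicative part. These subspaces are stable under $G_{F_{w}}$ and under $\End(A_{\Qb})$, and each is the orthogonal complement of the other for the Weil pairing. Thus $W_{w}=V^{c}_{w}/V^{m}_{w}$ has a perfect alternating pairing with values in $\Qp(1)$.

For $w\in\Sigma$ we have $W_{w}=V_{p}\cX_{w}$, where $\cX_{w}$ is a $p$-divisible group over $\Zp$ which is connected and has connected dual. So $W_{w}$ is crystalline, of dimension $2r_{w}$ say. The filtration of $D_{w}=D_{\cris}(W_{w})$ has jumps at $-1$ and $0$, the space $\Fil^{0}D_{w}$ has dimension $r_{w}$, and the slopes of $\varphi$ lie in the open interval $(-1,0)$. In particular $\varphi$ is not a scalar. Its eigenvalues are the numbers $\alpha/p$, where $\alpha$ runs over the Frobenius eigenvalues of the abelian part of the reduction which satisfy $0<v_{p}(\alpha)<1$.

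For a non-empty subset $\Sigma_{1}\subset\Sigma$, put $D=\bigoplus_{w\in\Sigma_{1}}D_{w}$, and let $G\subset\prod_{w\in\Sigma_{1}}\GL(D_{w})$ be the Tannaka group of $\bigoplus_{w\in\Sigma_{1}}W_{w}$ for the fibre functor $D_{\cris}$. We use the following standard facts \cite{Fon}. The group $G$ contains $\varphi$. Over $\Qpb$ there are isomorphisms $D_{w}\cong W_{w}$, compatible with tensor constructions, which identify $G$ with the Zariski closure of the image of $G_{\Qp}$. Finally, let $\bt(D)$ denote any finite direct sum of tensor powers of $D\otimes L$. Then $\bt(D)$ is weakly admissible, and its weakly admissible subobjects are stable under $G$.

We write $G'$ for the last term of the derived series of the identity component of $G$. It is perfect and normal in $G$.

\begin{lemma}\label{goursat}
Let $v,w\in\Sigma_{1}$ be distinct, with $v$ large and $w$ not linked to $v$. Then the image of $G'$ in $\GL(D_{v})\times\GL(D_{w})$ contains $\Sp(D_{v})\times1$.
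\end{lemma}
\begin{proof}
Let $\mathfrak{g}$ be the Lie algebra of the Zariski closure of the image of $G_{\Qp}$ in $\GL(W_{v})\times\GL(W_{w})$. It maps onto $\mathfrak{gsp}(W_{v})/\Qp\cong\fsp(W_{v})$, equivariantly for $G_{\Qp}$. This map does not factor through the image of $\mathfrak{g}$ in $\End(W_{w})$, because $w$ is not linked to $v$. So the kernel of $\mathfrak{g}\rightarrow\End(W_{w})$ is a subspace of $\mathfrak{gsp}(W_{v})$ which is normalised by $\fsp(W_{v})$ and is not central. It therefore contains $\fsp(W_{v})$. This proves the claim for $G$, and the claim for $G'$ follows since $\Sp(D_{v})$ is connected and perfect.
\end{proof}

\begin{prop}\label{crit}
Let $v\in\Sigma$.
\begin{enumerate}
\item[(i)] Suppose that $r_{v}=1$, and let $x^{2}-a_{v}x+p$ be the characteristic polynomial of $p\varphi$ on $D_{v}$. If $a_{v}\neq0$, then $v$ is large. If moreover $w$ is linked to $v$ and $r_{w}=1$, then $a_{w}^{2}=a_{v}^{2}$.
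\item[(ii)] Write the eigenvalues of $p\varphi$ on $D_{v}$ as $\alpha_{i},p/\alpha_{i}$ with $1\leq i\leq r_{v}$. If $p$ and the $\alpha_{i}$ are multiplicatively independent and $W_{v}$ is absolutely irreducible, then $v$ is large.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The polynomial is Eisenstein, so $W_{v}$ is irreducible and its monodromy group is reductive. The Lie algebra of this group does not consist of scalars, as the Hodge--Tate weights are distinct. If $v$ is not large, this Lie algebra is that of a torus, and it determines a line in $\fsp(W_{v})$ on which $G_{\Qp}$ acts by a character of order at most two. Being crystalline, the character is unramified. We obtain a non-zero $u\in\End(D_{v})$ of trace zero which preserves $\Fil^{0}D_{v}$ and satisfies $\varphi u\varphi^{-1}=\pm u$. The plus sign is impossible, since the centraliser of $\varphi$ is a quadratic field and its non-scalar elements preserve no line. The minus sign means that the eigenvalues of $\varphi$ have ratio $-1$, that is, $a_{v}=0$. If $w$ is linked to $v$ and $r_{w}=1$, then $\fsp(W_{v})\cong\fsp(W_{w})$, and comparing the traces of $\varphi$ gives $a_{v}^{2}/p-1=a_{w}^{2}/p-1$.

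(ii) Take $\Sigma_{1}=\{v\}$ and work over $\Qpb$. The powers of $\varphi$ are dense in a maximal torus of $\GSp(D_{v})$. A crystalline representation with finite image is unramified, so the component group of $G$ is generated by $\varphi$ and is therefore trivial. The Lie algebra of $G$ is the sum of that of the torus and certain root spaces. Draw an arrow $\mu\rightarrow\mu'$ between two weights of $D_{v}$ if $\mu'-\mu$ is a root of $G$. By irreducibility any weight can be reached from any other. The difference of any two distinct weights is a root of $\Sp(D_{v})$, so taking brackets shows that $\mu\rightarrow\mu'\rightarrow\mu''$ implies $\mu\rightarrow\mu''$ when $\mu\neq\mu''$. Hence $G$ has all the roots of $\Sp(D_{v})$.
\end{proof}

\begin{remark}
The irreducibility in (ii) holds whenever $\Fil^{0}D_{v}$ meets each of the finitely many $\varphi$-stable subspaces of $D_{v}\otimes\Qpb$ in the least possible dimension. Indeed such a subspace, of dimension $0<k<2r_{v}$, then has Hodge number $-\min(k,r_{v})$, and its Newton number is strictly greater.
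\end{remark}

\subsection{Logarithms of algebraic points}
For an abelian variety $B$ over $\Qb$, let $\log:B(\Qpb)\rightarrow\Lie B\otimes_{\Qb}\Qpb$ be the $p$-adic logarithm. The next result is a weak form of a theorem of Waldschmidt \cite{Wal1,Wal2}. For completeness we include the standard proof by Laurent's interpolation determinants.

\begin{prop}\label{trans}
Let $\fw\subset\Lie B\otimes\Qpb$ be a subspace which contains the Lie algebra of no non-zero abelian subvariety. Then the group of $P\in B(\Qb)$ with $\log P\in\fw$ has rank at most a constant $c(g)$ depending only on $g=\dim B$.
\end{prop}
\begin{proof}
If $\fw=0$ the group is torsion, so we may take $c(1)=0$ and assume that $1\leq n=\dim\fw\leq g-1$. Arguing by induction, put $c=c(g-1)$, and let $P_{1},\ldots,P_{l}$ be independent points of the group, with $l>c$. Embed $B$ in projective space and choose affine coordinates vanishing at the origin. After replacing the $P_{i}$ by multiples, we can choose linear coordinates $z_{1},\ldots,z_{n}$ on $\fw$ such that the affine coordinates of $\exp(z)$ are power series with integral coefficients, and such that the coordinates of each $\log P_{i}$ are divisible by $p$. Put $Y(s)=\{\sum s_{i}P_{i}:0\leq s_{i}\leq s\}$.

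We use Philippon's zero estimate \cite{Phi}. If a form of degree $\delta$ vanishes on $Y(gs)$ but not on $B$, it provides a proper abelian subvariety $C$ such that the image of $Y(s)$ in $B/C$ has $O(\delta^{g})$ elements, the constant depending only on the embedding. By induction at least $l-c$ of the $P_{i}$ are independent modulo $C$, so $s^{l-c}\ll\delta^{g}$. We can therefore choose $s\asymp\delta^{g/(l-c)}$ such that there is no such form. Then there are $N\asymp\delta^{g}$ monomials of degree at most $\delta$ in the affine coordinates, and $N$ points of $Y(gs)$, for which the determinant $\Delta$ of the values is non-zero.

These points lie in a fixed number field and have height $O(s^{2})$. The product formula gives $v_{p}(\Delta)\ll N(\delta s^{2}+\log N)$. On the other hand, expand the monomials as power series in $z$ and apply the Cauchy--Binet formula. This shows that $v_{p}(\Delta)$ is at least the smallest possible sum of the degrees of $N$ distinct monomials in $n$ variables, so $v_{p}(\Delta)\gg N^{1+1/n}$. Thus $\delta^{g/(g-1)}\ll\delta^{1+2g/(l-c)}$, and letting $\delta$ grow we find $l\leq c+2g(g-1)$.
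\end{proof}

\section{The logarithm matrix and its Galois group}

\subsection{Coleman maps}
Let $w\in\Sigma$ and $T_{w}=T_{p}\cX_{w}$. Choose a basis of the lattice $D_{\cris}(T_{w})$ whose first $r_{w}$ members span $\Fil^{0}$, and identify $\varphi$ with its matrix. Let $\pi$ be the projection onto the last $r_{w}$ coordinates. The matrices
$$
C_{m}=\bigl(1+(\Phi_{m}/p-1)\pi\bigr)\varphi^{-1}
$$
have entries in $\Zp[X]$. Generalising a construction of Sprung, B\"uy\"ukboduk and Lei \cite[Section 2.2]{BL} define $M_{w}=\lim_{n}\varphi^{n+1}C_{n}\cdots C_{1}$, which has entries in $\cH_{1}$. For every $n\geq 0$ we can rewrite this as
\begin{equation}\label{prod}
\varphi^{-n-1}M_{w}=\prod_{m>n}\bigl(1+(\Phi_{m}/p-1)\varphi^{m-n}\pi\varphi^{n-m}\bigr)\cdot C_{n}\cdots C_{1},
\end{equation}
where $m$ increases from right to left.

\begin{lemma}\label{matrix}
The matrix $M_{w}$ has the following properties.
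\begin{enumerate}
\item[(i)] The norms $\|\varphi^{-n}M_{w}\|_{n}$ are bounded.
\item[(ii)] If $\zeta$ has order $p^{n}>1$, the image of $M_{w}(\zeta-1)$ is $\varphi^{n+1}\Fil^{0}D_{w}\otimes\Qpb$.
\item[(iii)] The determinant of $M_{w}$ is a non-zero constant times $\ell^{r_{w}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any two slopes of $\varphi$ differ by less than $1$, so $\varphi^{k}\pi\varphi^{-k}$ has norm $O(p^{hk})$ for some $h<1$. Now (i) follows from \eqref{norms} and \eqref{prod}. At $X=\zeta-1$, the factors with $m>n$ are the identity, $C_{n}$ has image $\Fil^{0}$, and $C_{m}$ is invertible for $m<n$. This gives (ii). For (iii), take determinants in \eqref{prod} with $n=0$.
\end{proof}

The next proposition packages the results of \cite{BL}. The passage to the unramified tower follows Loeffler--Zerbes \cite{LZ} and Lei--Sprung \cite{LS}.

\begin{prop}\label{col}
Let $\psi$, $\Gamma$ and $\Lambda$ be as in Section \ref{iw}. There is a $\Lambda$-linear map
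$$
\Col_{w}:H^{1}(\Qp,W_{w,\Lambda})\rightarrow\Lambda^{2r_{w}}
$$
with the following property. If $\theta=\psi\chi$ satisfies $\theta(\gamma_{w})\neq1$, then $\Col_{w}$ specialises to an isomorphism $H^{1}(\Qp,W_{w,\theta})\cong\Qpb^{2r_{w}}$ which takes $H^{1}_{f}(\Qp,W_{w,\theta})$ onto the kernel of $M_{w}(\theta(\gamma_{w})-1)$.
\end{prop}
\begin{proof}
Let $K/\Qp$ be finite and unramified, and put $G_{\infty}=\Gal(K(\mu_{p^{\infty}})/K)$ and $X=\gamma-1$. By \cite[Theorem 1.1]{BL}, Perrin-Riou's regulator \cite{PR1} factors as $\mathcal{L}^{K}=M_{w}\cdot\Col^{K}$, where
$$
\Col^{K}:H^{1}_{\Iw}(K(\mu_{p^{\infty}}),T_{w})\rightarrow\cO_{K}\otimes\Zp[[G_{\infty}]]^{2r_{w}}.
$$
(The logarithm matrix over $K$ is the tensor product of $M_{w}$ with the Frobenius of $\cO_{K}$, and we have absorbed the latter into $\Col^{K}$.) At a character $\eta$ of conductor $p^{n}>1$, the value of $\mathcal{L}^{K}(z)$ is a non-zero multiple of $\varphi^{n}$ applied to the dual exponential of the $\eta$-component of $z$ \cite[Sections 2.1 and 2.3]{BL}. The map $\Col^{K}$ becomes an isomorphism on inverting $p$ and $X$; this is a consequence of Perrin-Riou's formula for the determinant of $\mathcal{L}^{K}$ \cite[Section 2.5]{BL}.

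The maps $\Col^{K}$ commute with $\Gal(K/\Qp)$ and turn corestriction into trace. Let $K$ run through an unramified extension with Galois group $U$, chosen so that the character defining $W_{w,\Lambda}$ factors through $U\times G_{\infty}$. Since $\varprojlim\cO_{K}$ is free of rank one over $\Zp[[U]]$, we obtain in the limit a map from Iwasawa cohomology to $\Zp[[U\times G_{\infty}]]^{2r_{w}}$.

By Raynaud's results \cite{Ray}, neither $\cX_{w}[p]$ nor its dual has a non-zero point over $\Qp^{\mathrm{ab}}$, for such a point would give rise to a non-zero \'etale or multiplicative subgroup scheme. Hence the Iwasawa cohomology is a projective module concentrated in degree one, and its formation commutes with base change. We let $\Col_{w}$ be the base change to $\Lambda$ of the map above. Its specialisation at $\theta$ is, up to a non-zero scalar, the $\theta$-component of some $\Col^{K}$. The kernel of the dual exponential on $H^{1}(\Qp,W_{w,\theta})$ is $H^{1}_{g}=H^{1}_{f}$, and the result follows.
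\end{proof}

\subsection{Difference equations}

\begin{lemma}\label{subst}
Let $\varepsilon\in L$ be a $p$-power root of unity, and let $b\in\Zp$ be non-zero, of valuation $k$. Then
$$
\varphi^{k}M_{w}\bigl(\varepsilon(1+X)^{b}-1\bigr)\in M_{w}(X)\,\GL_{2r_{w}}(\cF_{1}).
$$
\end{lemma}
\begin{proof}
Let $f$ be a column of the left-hand side. For large $n$, the substitution takes the $n$-th disc into the $(n-k)$-th, and takes roots of unity of order $p^{n}$ to roots of unity of order $p^{n-k}$. By Lemma \ref{matrix}, the norms $\|\varphi^{-n}f\|_{n}$ are bounded, and $f(\zeta-1)\in\varphi^{n+1}\Fil^{0}D_{w}\otimes\Qpb$ when $\zeta$ has order $p^{n}$ and $n$ is large. After multiplying $f$ by a non-zero polynomial, this holds for all $n\geq1$.

Let $\Delta$ be the determinant of $M_{w}$ with one column replaced by $f$. Then $\|\Delta\|_{n}\ll|\det\varphi|^{n}=p^{nr_{w}}$. At each $\zeta\neq1$ all the columns lie in a subspace of codimension $r_{w}$, so $\ell^{r_{w}}$ divides $\Delta$ in $\cH_{1}$. By \eqref{norms} the quotient lies in $\Lambda_{1}$. Cramer's rule now shows that $M_{w}^{-1}f$ has entries in $\cF_{1}$. Finally, the left-hand side has non-zero determinant.
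\end{proof}

\subsection{The Galois group}
Fix $\Sigma_{1}$, and let $D$, $G$ and $G'$ be as in Section \ref{mon}. Put $2r=\dim D$ and $M=\bigoplus_{w\in\Sigma_{1}}M_{w}$. The space
$$
\bM=M\cdot\cF_{1}^{2r}\subset\cK_{1}\otimes D
$$
is an $\cF_{1}$-structure on $\cK_{1}\otimes D$, and it induces an $\cF_{1}$-structure $\bt(\bM)$ on $\cK_{1}\otimes_{L}\bt(D)$. By Lemma \ref{subst}, these structures are stable under each $\sigma_{a}$, and under the operator
\begin{equation}\label{frob}
f(X)\mapsto\varphi f\bigl((1+X)^{p}-1\bigr).
\end{equation}
Call an $L$-subspace of $\bt(D)$ \emph{rational} if its $\cK_{1}$-span has a basis in $\bt(\bM)$. Applying \eqref{frob}, we see that $\varphi$ takes rational subspaces to rational subspaces.

\begin{lemma}\label{wa}
A rational line in $\bt(D)$ which is stable under $\varphi$ is stable under $G$.
\end{lemma}
\begin{proof}
Let $e$ span the line, with $\varphi e=\alpha e$ and $e\in\Fil^{-m}\setminus\Fil^{-m+1}$, so that $m\geq0$. Clearing denominators, we find a non-zero $h\in\cH_{1}$ and a vector $y$ over $\Lambda_{1}$ with $he=\bt(M)y$. Lemma \ref{matrix}(i) gives $\|h\|_{n}\ll|\alpha|^{n}$.

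Let $\zeta$ have order $p^{n}>1$, and put $t=1+X-\zeta$. By Lemma \ref{matrix}(ii),
$$
\varphi^{-n-1}\bt(M)y\in\sum_{i\geq0}t^{i}\,\Qpb[[t]]\otimes_{L}\Fil^{-i}\bt(D).
$$
Reducing modulo $\Fil^{-m+1}$ shows that $t^{m}$ divides $h$. Thus $\ell^{m}$ divides $h$, and $\|h\|_{n}\gg p^{nm}$. It follows that $v_{p}(\alpha)\leq-m$. The reverse inequality holds because $\bt(D)$ is weakly admissible. So the line is itself weakly admissible, and hence stable under $G$.
\end{proof}

\begin{theorem}\label{galois}
Let $\fa$ be an open subgroup of $\Zp^{\times}$, and suppose that $f\in\bt(\bM)$ satisfies $\sigma_{a}f\in\cF_{1}f$ for all $a\in\fa$. Then $f$ is fixed by $G'$.
\end{theorem}
\begin{proof}
Expanding in powers of $\log(1+X)$ shows that $\cK_{1}^{\fa}=L$. Among the finite dimensional $\cF_{1}$-vector spaces with a semilinear action of $\fa$, consider the rigid abelian tensor subcategory generated by $\bM$. Its objects become trivial over $\cK_{1}$, so $\bN\mapsto(\cK_{1}\otimes\bN)^{\fa}$ is a fibre functor over $L$. It takes $\bM$ to $D\otimes L$. Let $\bG\subset\GL(D\otimes L)$ be the Tannaka group. Taking $\cK_{1}$-spans matches the $\fa$-stable subspaces of $\bt(\bM)$ with the $\bG$-stable subspaces of $\bt(D)$, and the latter are exactly the rational subspaces.

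By Chevalley's theorem, every closed subgroup of $\GL(D\otimes L)$ is the stabiliser of a line in some $\bt(D)$. Apply this first to $\bG$. The image of the line under $\varphi$ is again rational, so $\bG\subset\varphi\bG\varphi^{-1}$, and therefore $\varphi$ normalises $\bG$. Next apply it to the closed subgroup $\widetilde{\bG}$ generated by $\bG$ and $\varphi$. The line is now rational and $\varphi$-stable, so $G\subset\widetilde{\bG}$ by Lemma \ref{wa}. Since $\widetilde{\bG}/\bG$ is abelian, $\bG$ contains the derived group of $G$, and in particular it contains $G'$. Thus $G'$ preserves the line $\cK_{1}f$. Being perfect, it acts trivially on this line.
\end{proof}

\section{Specialisations in several variables}
We keep the notation of the last subsection. Let $\Gamma\cong\Zp^{d}$, and let $\fU$ be a generic ultrafilter on $\widehat{\Gamma}$. For each $w\in\Sigma_{1}$, suppose given an element $g_{w}\neq1$ of $\Gamma$ and a $p$-power root of unity $\varepsilon_{w}\in L$. Put
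$$
\sM=\bigoplus_{w\in\Sigma_{1}}M_{w}(\varepsilon_{w}g_{w}-1)\in\GL_{2r}(\cK).
$$
For almost all $\chi$, the kernel $x_{1}(\chi)$ of $\sM(\chi)$ has dimension $r$. Let $x_{1}\subset\Omega^{2r}$ be the ultraproduct of these kernels, and let $\bN$ be the smallest $\cF$-subspace of $\bigwedge^{r}\cF^{2r}$ whose $\Omega$-span contains the line $\bigwedge^{r}x_{1}$.

\begin{theorem}\label{dense}
Let $v\in\Sigma_{1}$ be large. Suppose that $g_{v}$ and $g_{w}$ are independent over $\Zp$ for every $w\in\Sigma_{1}$ linked to $v$. Then $\cK\otimes\bN$ is stable under $\sM^{-1}\Sp(D_{v})\sM$, where $\Sp(D_{v})$ acts trivially on $D_{w}$ for $w\neq v$.
\end{theorem}
\begin{proof}
Let $\fa$ be the image of $\Gal(\Qpb/L)$ under the cyclotomic character, and let $a\in\fa$. As $\varepsilon_{w}^{a}=\varepsilon_{w}$, Lemma \ref{subst} gives $\sigma_{a}\sM=\sM B_{a}$ with $B_{a}\in\GL_{2r}(\cF)$. Hence $x_{1}(\chi^{a})=B_{a}(\chi)^{-1}x_{1}(\chi)$ for almost all $\chi$. Let $\nu$ be a linear form with coefficients in $\Lambda$ which annihilates $\bN$, so that $\nu(\chi)$ annihilates $\bigwedge^{r}x_{1}(\chi)$ for almost all $\chi$. Applying an element of $\Gal(\Qpb/L)$ above $a$, we see that $\nu(\chi^{a})$ annihilates $\bigwedge^{r}x_{1}(\chi^{a})$ for the same $\chi$. Therefore $(\sigma_{a}\nu)\circ\bigwedge^{r}B_{a}^{-1}$ also annihilates $\bN$. This says that $(\bigwedge^{r}\sM)\bN$ is stable under $\sigma_{a}$.

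Its top exterior power is thus spanned by a vector $f=\bt(\sM)y$, where $y$ has entries in $\Lambda$, such that $\sigma_{a}f\in\cF f$ for all $a\in\fa$. It is enough to show that $\Sp(D_{v})$ fixes $f$.

Let $s:\Gamma\rightarrow\Zp$ be a homomorphism with $s(g_{w})\neq0$ for all $w\in\Sigma_{1}$. Put $k_{w}=v_{p}(s(g_{w}))$, and let $t_{s}$ be the automorphism of $D$ which is $\varphi^{k_{w}}$ on $D_{w}$. The specialisation $s^{*}:\cH\rightarrow\cH_{1}$ given by $g\mapsto(1+X)^{s(g)}$ commutes with $\sigma_{a}$. By Lemma \ref{subst} we have $t_{s}s^{*}f\in\bt(\bM)$. The identity $f\wedge\sigma_{a}f=0$ survives specialisation, so Theorem \ref{galois} applies and shows that $t_{s}^{-1}G't_{s}$ fixes $s^{*}f$. Now $t_{s}$ is locally constant in $s$. An element of $\cH$ which is killed by $s^{*}$ for all $s$ in a non-empty open subset of $\Hom(\Gamma,\Zp)$ is zero, as one sees from the homogeneous terms of its expansion in logarithmic coordinates. It follows that $t_{s}^{-1}G't_{s}$ fixes $f$ itself.

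Let $Q$ be the group generated by all the $t_{s}^{-1}G'(\Qpb)t_{s}$, and write $\mathsf{S}=\Sp(D_{v})(\Qpb)$. The image of $Q$ in $\GL(D_{v})$ is $\mathsf{S}$. For $w\neq v$ let $Q_{w}$ be the normal subgroup of $Q$ acting trivially on $D_{w}$. We claim that $Q_{w}$ also maps onto $\mathsf{S}$. If $w$ is not linked to $v$, this follows from Lemma \ref{goursat}. If $w$ is linked to $v$, then $g_{v}$ and $g_{w}$ are independent, so $k_{v}-k_{w}$ takes every integer value as $s$ varies. Since $\varphi$ normalises $G'$, the values $0$ and $1$ show that the image of $Q$ in $\GL(D_{v})\times\GL(D_{w})$ contains both $(u_{v},u_{w})$ and $(\varphi^{-1}u_{v}\varphi,u_{w})$ for every $u\in G'(\Qpb)$. The image of $Q_{w}$ is then a normal subgroup of $\mathsf{S}$ containing the commutator of $\varphi$ with every element of $\mathsf{S}$. As $\varphi$ is not a scalar on $D_{v}$, this subgroup is not central, and so it is $\mathsf{S}$.

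Finally, $\mathsf{S}$ is perfect, so taking iterated commutators shows that $\bigcap_{w\neq v}Q_{w}$ maps onto $\mathsf{S}$. Thus $\mathsf{S}\subset Q$, and $\mathsf{S}$ fixes $f$.
\end{proof}

\section{Application to Selmer groups}
Let $S$ be a finite set of places of $F$ containing the infinite places, the primes dividing $\mathfrak{m}p$ and the primes of bad reduction. Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$. For a finite order character $\theta$ of $\Gal(F_{\infty}/F)$, put
$$
H_{w}(\theta)=H^{1}(F_{w},W_{w,\theta}),\qquad H(\theta)=\bigoplus_{w\in\Sigma}H_{w}(\theta),\qquad x(\theta)=\bigoplus_{w\in\Sigma}H^{1}_{f}(F_{w},W_{w,\theta}).
$$
Consider the elements of $\bigoplus_{w\mid p}H^{1}(F_{w},V^{c}_{w,\theta})$ whose image in $\bigoplus_{w\mid p}H^{1}(F_{w},V_{\theta})$ is the localisation of a class in $H^{1}(G_{F,S},V_{\theta})$. We let $J(\theta)$ be the image of this space in $H(\theta)$.

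Local duality gives perfect pairings between $H_{w}(\theta)$ and $H_{w}(\theta^{-1})$. Under their sum,
\begin{equation}\label{orth}
x(\theta)\perp x(\theta^{-1})\qquad\text{and}\qquad J(\theta)\perp J(\theta^{-1}).
\end{equation}
The first relation is \cite[Proposition 3.8]{BK}. The second is global reciprocity, since the Weil pairing on $V^{c}_{w}$ factors through $W_{w}$. There is no contribution from a prime $u\nmid p$: the torsion of $A$ over any finite extension of $F_{u}$ is finite, so $H^{0}(F_{u},V_{\theta^{\pm1}})=0$ and hence $H^{1}(F_{u},V_{\theta})=0$.

From now on we fix a large prime $v$, and we embed $F$ in $\Qb\subset\Qpb$ by means of $v$.

\begin{definition}
A character $\theta$ is \emph{small} if every element of $J(\theta)\cap x(\theta)$ has component zero in $H_{v}(\theta)$.
\end{definition}

This property is preserved by the action of $\Gal(\Qpb/\Qp)$ on characters.

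\begin{theorem}\label{small}
There are finitely many $v$-relations such that, if $\theta$ satisfies none of them, then $\theta$ or $\theta^{-1}$ is small.
\end{theorem}
\begin{proof}
Suppose not. Then there is an ultrafilter which contains the set of $\theta$ for which neither $\theta$ nor $\theta^{-1}$ is small, and which contains the solution set of no $v$-relation. Choose $\psi$ and $\Gamma$ as in Lemma \ref{generic}, and write $\theta=\psi\chi$. Let $g_{w}$ be the image of $\gamma_{w}$ in $\Gamma$, put $\varepsilon_{w}=\psi(\gamma_{w})$, and let $\Sigma_{1}=\{w\in\Sigma:g_{w}\neq1\}$. No $v$-relation holds on the whole of $\psi\widehat{\Gamma}$. Since $\psi$ has finite order, it follows that $v\in\Sigma_{1}$ and that the hypothesis of Theorem \ref{dense} is satisfied.

Let $H$, $H_{w}$, $J$ and $x$ be the ultraproducts of the spaces defined above. By \eqref{ultra}, the $\Omega$-vector space $H$ has an $\cF$-structure for which the $H_{w}$ and $J$ are defined over $\cF$. Write $x=x_{1}\oplus x_{0}$ according to the partition of $\Sigma$ into $\Sigma_{1}$ and its complement. By Proposition \ref{col}, the maps $\Col_{w}$ give an isomorphism $\bigoplus_{w\in\Sigma_{1}}H_{w}\cong\Omega^{2r}$, defined over $\cF$, under which $x_{1}$ is the subspace considered in the previous section.

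The subspace $x_{0}$ is defined over $\cF$. Indeed, if $w\in\Sigma\setminus\Sigma_{1}$, then every $\chi$ is unramified at $w$. Let $K/F_{w}$ be the extension cut out by $\psi$, and let $K_{m}$ be the layers of its unramified $\Zp$-extension. The trace maps between the rings $\cO_{K_{m}}$ are surjective. Apply the exponential and Kummer maps to the trace-compatible systems in $p\Lie\cX_{w}\otimes\cO_{K_{m}}$. This gives classes in the finitely generated module $H^{1}(F_{w},W_{w,\Lambda})$ whose specialisations span $H^{1}_{f}(F_{w},W_{w,\theta})$ for every $\chi$.

Put $k=\dim(J\cap x)$. For a subspace $y\subset H$, the inequality $\dim(J\cap y)\geq k$ is equivalent to
$$
\Bigl(\bigwedge\nolimits^{\dim y}y\Bigr)\wedge\Bigl(\bigwedge\nolimits^{\dim J-k+1}J\Bigr)=0.
$$
For $y=y_{1}\oplus x_{0}$ with $\dim y_{1}=r$, this is a linear condition on $\bigwedge^{r}y_{1}$ which is defined over $\cF$. It holds for $x_{1}$, and so it holds on all of $\bN$.

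Now extend scalars to an algebraically closed extension of $\cF$ containing both $\Omega$ and $\cK$. Let $\mathsf{S}$ be the group $\sM^{-1}\Sp(D_{v})\sM$, acting on $H_{v}$ and fixing the other summands of $H$. By Theorem \ref{dense} we have $\dim(J\cap ux)\geq k$ for all $u\in\mathsf{S}$. In other words, the rank of the map
$$
x\rightarrow H/J,\qquad z\mapsto uz,
$$
is greatest at $u=1$. The minors of size one more than this rank therefore vanish on $\mathsf{S}$. Differentiating them at $u=1$ shows that the derivative of the map takes its kernel into its image:
$$
\xi(J\cap x)\subset J+x\qquad\text{for all }\xi\in\Lie\mathsf{S}.
$$
Almost all $\theta$ fail to be small, so some $z\in J\cap x$ has a non-zero component in $H_{v}$. A symplectic Lie algebra sends any non-zero vector of its standard representation onto the whole space. Hence $H_{v}=(\Lie\mathsf{S})z\subset J+x$.

Thus $H_{v}(\theta)\subset J(\theta)+x(\theta)$ for almost all $\theta$. By \eqref{orth}, every element of $J(\theta^{-1})\cap x(\theta^{-1})$ is then orthogonal to $H_{v}(\theta)$. So $\theta^{-1}$ is small for almost all $\theta$, which is a contradiction.
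\end{proof}

Let $\pr:\Lie A\otimes_{F}\Qpb\rightarrow\Lie\cX_{v}\otimes\Qpb$ be the natural surjection, and extend $\lambda=\pr\circ\log$ linearly to $A(\Qb)\otimes\Qpb$.

\begin{lemma}\label{kummer}
If $\theta$ is small, then $\lambda$ vanishes on the $\theta$-eigenspace of $A(F_{\infty})\otimes\Qpb$.
\end{lemma}
\begin{proof}
An element $P$ of the eigenspace has a Kummer class in $H^{1}(G_{F,S},V_{\theta})$. Let $w\mid p$, and let $K/F_{w}$ be a finite Galois extension over which $A$ is semistable and $\theta$ is trivial. Every point of $A(K)$ has a non-zero multiple in the formal group. So the localisation of the class at $w$ comes from a Kummer class in $H^{1}(K,V^{c}_{w,\theta})^{\Gal(K/F_{w})}=H^{1}(F_{w},V^{c}_{w,\theta})$. For $w\in\Sigma$, the image of the latter in $H_{w}(\theta)$ is a Kummer class for $\cX_{w}$. In this way $P$ gives an element of $J(\theta)\cap x(\theta)$, whose component at $v$ must vanish. By \cite[Example 3.10]{BK}, the Kummer map of $\cX_{v}$ is the logarithm followed by an isomorphism $\Lie\cX_{v}\otimes K\cong H^{1}_{f}(K,W_{v})$. Hence $\lambda(P)=0$.
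\end{proof}

\section{Bounding Mordell--Weil groups}
We first describe the kernel of $\lambda$. Each element of $\End^{0}(A_{\Qb})=\End(A_{\Qb})\otimes\Q$ commutes with an open subgroup of $G_{F_{v}}$. Since $v$ is large, it acts on $W_{v}$ by a scalar. This defines a ring homomorphism $\epsilon:\End^{0}(A_{\Qb})\rightarrow\Qp$, whose image is a number field $R\subset\Qb$. There is therefore a central idempotent $e$ such that $\epsilon$ identifies $e\End^{0}(A_{\Qb})$ with $R$, and it cuts out a simple abelian subvariety $A_{1}\subset A_{\Qb}$ with $\End^{0}(A_{1})=R$. Scalars are self-adjoint for the pairing on $W_{v}$, so the Rosati involution is trivial on $R$. By positivity, $R$ is totally real.

An endomorphism of a $p$-divisible group over a $p$-adic integer ring is determined by its action on the Tate module. Hence $\lambda(\alpha P)=\epsilon(\alpha)\lambda(P)$ for every endomorphism $\alpha$ of $A_{\Qb}$. For a number field $E\subset\Qb$, the restriction of $\lambda$ to $A(\Qb)\otimes E$ therefore factors as
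$$
A(\Qb)\otimes E\xrightarrow{\ q\ }(A_{1}(\Qb)\otimes\Q)\otimes_{R}RE\xrightarrow{\ \lambda_{1}\ }\Lie\cX_{v}\otimes\Qpb,
$$
where $q(P\otimes c)=eP\otimes c$.

\begin{lemma}\label{kernel}
The kernel of $\lambda_{1}$ has finite dimension over $\Q$.
\end{lemma}
\begin{proof}
Let $c_{1},\ldots,c_{k}$ be a basis of $RE$ over $R$. Put $B=A_{1}^{k}$, and let $\fw\subset\Lie B\otimes\Qpb$ be the kernel of $(z_{i})\mapsto\sum c_{i}\pr(z_{i})$. The source of $\lambda_{1}$ is then $B(\Qb)\otimes\Q$, and its kernel consists of the elements with logarithm in $\fw$. A non-zero abelian subvariety of $B$ contains the image of a non-zero homomorphism $(\alpha_{i}):A_{1}\rightarrow B$. If its Lie algebra were contained in $\fw$, we would have $\sum c_{i}\epsilon(\alpha_{i})=0$, because $\pr$ is non-zero on $\Lie A_{1}$. This is impossible, so Proposition \ref{trans} applies.
\end{proof}

We can now prove the results stated in the introduction.

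\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Theta$ be the set of characters satisfying none of the relations of Theorem \ref{small}. It is stable under $\Gal(\Qb/\Q)$. So the sum of the $\theta$-eigenspaces of $A(F_{\infty})\otimes\Qpb$ for $\theta\in\Theta$ has the form $N\otimes_{\Q}\Qpb$, where $N\subset A(F_{\infty})\otimes\Q$ is stable under $G_{F}$. It suffices to prove that $N$ has finite dimension, since the finitely many characters occurring in $N$ will then satisfy a common relation $\theta(\gamma_{v})^{p^{n}}=1$.

Let $m$ be the order of the prime-to-$p$ part of $\Gal(F_{\infty}/F)$, and take $E=\Q(\mu_{m})$. All our characters have values in $E(\mu_{p^{\infty}})$, which is totally ramified over $E$ above $p$. Hence two characters which are conjugate over $E$ are also conjugate over $\Qp$, and one is small if and only if the other is. Decompose $N\otimes E=\bigoplus_{o}N_{o}$, where $o$ runs over the $\Gal(\Qb/E)$-orbits in $\Theta$. Complex conjugation on $E$ interchanges $N_{o}$ and $N_{o^{-1}}$. By Theorem \ref{small} and Lemma \ref{kummer}, the map $\lambda$ vanishes on at least one of these two spaces. Thus, if $N'$ is the kernel of $\lambda$ on $N\otimes E$, then
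$$
N\otimes E=N'+\overline{N'}.
$$
By Lemma \ref{kernel}, the space $q(N')$ has finite dimension. As $R$ is totally real, complex conjugation acts on the target of $q$ and commutes with $q$. So $q(\overline{N'})$ also has finite dimension, and therefore so does $eN$.

Since $N$ is stable under $G_{F}$, the space $e'N$ has finite dimension for every $G_{F}$-conjugate $e'$ of $e$. The sum of the distinct conjugates is a non-zero idempotent defined over $F$. It is equal to $1$, because $A$ is simple over $F$. Hence $N$ has finite dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that there is an isolated prime, as otherwise $F'/F$ is finite. By Theorem \ref{thm2}, there is an $n$ such that every character occurring in $A(F')\otimes\Qpb$ is trivial on $\gamma_{v}^{p^{n}}$ for every isolated $v$. These elements generate an open subgroup of $\Gal(F'/F)$. If $F_{0}$ is its fixed field, then $A(F')/A(F_{0})$ is a torsion group.

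The variety $A$ does not have complex multiplication, since it has a large prime. By a theorem of Zarhin \cite{Zar}, a simple abelian variety over $F$ without complex multiplication has finite torsion over $F^{\mathrm{ab}}$. Let $t$ be the order of the torsion subgroup of $A(F')$. For $P\in A(F')$ and $\tau\in\Gal(F'/F_{0})$, the point $\tau P-P$ is torsion, and so $tP\in A(F_{0})$. Thus $A(F')$ is finitely generated by the Mordell--Weil theorem.

For the last assertion, note that the inertia groups above $p$ generate an open subgroup of $\Gal(F_{\infty}/F)$, by the finiteness of ray class groups.
\end{proof}

Corollary \ref{cor1} follows from Theorem \ref{thm1} and Proposition \ref{crit}(i).

\begin{proof}[Proof of Corollary \ref{cor2}]
By Hyp($\Sigma$), the prime $p$ splits in $F$. The inertia groups of the two primes above $p$ are independent in the Galois group $\Gamma\cong\Zp^{2}$. So a $v$-relation says that $\theta$ is trivial on a certain element $g\neq1$ of $\Gamma$, and it holds for $O(p^{n})$ characters of $\Gamma/\Gamma^{p^{n}}$. The $\theta$-eigenspace of the Mordell--Weil group embeds in $H^{1}(G_{F,S},V_{\theta})$. The dimension of this space is bounded independently of $\theta$, since it is computed by specialising a fixed complex of finite free $\Lambda$-modules. Now apply Theorem \ref{thm2}.
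\end{proof}

We finish by checking the example given in the introduction.

\begin{example}
Over $\mathbb{F}_{3}$, consider the smooth curves of genus two
$$
C_{1}:y^{2}=x^{5}+x^{3}+x^{2}+2,\qquad C_{2}:y^{2}=x^{5}+x^{2}+2.
$$
Each has $3$ points over $\mathbb{F}_{3}$, and they have $15$ and $9$ points respectively over $\mathbb{F}_{9}$. Their characteristic polynomials of Frobenius are therefore
$$
x^{4}-x^{3}+3x^{2}-3x+9\qquad\text{and}\qquad(x^{2}-3x+3)(x^{2}+2x+3),
$$
and both curves have $3$-rank one. For $C_{1}$, the number $a$ is the root of $a^{2}-a-3$ lying in $3\Z_{3}$, so $a^{2}$ is irrational and the quartic is irreducible over $\Q$. For $C_{2}$ we have $a=3$.

Now let $F$ be a quadratic field in which $3$ splits, and let $C/F$ be any curve of genus two reducing to $C_{1}$ and $C_{2}$ at the two primes above $3$. Its Jacobian is simple over $F$, since that of $C_{1}$ is simple over $\mathbb{F}_{3}$. By Corollary \ref{cor1}, its points over the ray class field of conductor $\mathfrak{m}3^{\infty}$ form a finitely generated group, for every $\mathfrak{m}$. The curve in the introduction is of this kind, because $-(1+\sqrt{-2})$ reduces to $1$ and to $0$ at the two primes above $3$.
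\end{example}

\end{document}
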